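\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\iv}{^{-1}}
\DeclareMathOperator{\Out}{Out}

\title[Isomorphisms of the groups $T_{n,r}$]{Isomorphisms and Commensurations of\\ the Higman--Thompson Groups $T_{n,r}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Higman--Thompson groups $T_{n,r}$ of piecewise linear
homeomorphisms of the circle. We show that $T_{n,r}$ and $T_{n',s}$ are
isomorphic if and only if they are abstractly commensurable, and that this
happens exactly when $n=n'$ and $\gcd(r,n-1)=\gcd(s,n-1)$. In general the
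isomorphisms cannot be realized by piecewise linear maps. We also show that,
for $n\ge3$, the outer automorphism group of $T_{n,r}$ has elements of every
order coprime to $n-1$.
\end{abstract}

\maketitle

\section*{Introduction}

Higman \cite{higman} extended Thompson's group $V$ to a family $G_{n,r}$ of
finitely presented, virtually simple groups, and Brown \cite{brown} studied the
corresponding extensions $F_{n,r}$ and $T_{n,r}$ of Thompson's groups $F$ and
$T$. Two of these three families have been classified. The isomorphism type of
$F_{n,r}$ depends on $n$ alone and determines it \cite{brown}. Higman showed
that $G_{n,r}\cong G_{n',s}$ forces $n=n'$ and $\gcd(r,n-1)=\gcd(s,n-1)$, and
Pardo \cite{pardo} proved the converse.

The classification of the circle groups $T_{n,r}$ has remained open; see
Liousse \cite{liousse} and the notes in Bieri and Strebel \cite{bs}. Liousse
obtained necessary conditions from rotation numbers. In the other direction,
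piecewise linear changes of coordinates allow one to alter $r$ by a multiple of
$n-1$, or to multiply it by a divisor of $n$. For the analogous groups with a
non-cyclic group of slopes, every isomorphism is piecewise linear
\cite{bs,liousse}, but the cyclic case is less rigid. Although $\Out(T)$ has
order two by a theorem of Brin \cite{brin}, Brin and Guzm\'an \cite{bg} found
automorphisms which are not piecewise linear when $n\ge3$. Olukoya
\cite{olukoya} described the automorphisms of $T_{n,r}$ by transducers, and
showed that $\Out(T_{n,r})$ depends only on $n$ and $\gcd(r,n-1)$. These results
do not decide, for instance, whether $T_{5,1}$ and $T_{5,3}$ are isomorphic.

Here we prove that $n$ and $\gcd(r,n-1)$ form a complete set of invariants for
$T_{n,r}$, both up to isomorphism and up to abstract commensurability. The same
construction shows that, for $n\ge3$, the group $\Out(T_{n,r})$ has elements of
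every order coprime to $n-1$. Brin and Guzm\'an left open whether the orders of
torsion elements are bounded in the outer automorphism groups they studied. For
the circle groups, then, they are not.

Our starting point is the method by which Burillo, Cleary and R\"over
\cite{bcr} determined the commensurator of $F$. A subgroup of finite index
contains a simple group of elements with small support, so a reconstruction
theorem applies to it, and every commensuration becomes a conjugation. For
$T_{n,r}$ this gives the two invariants at once. It also shows that an
isomorphism has to be sought among homeomorphisms of the circle, whereas the
isomorphisms in Pardo's theorem are free to ignore the cyclic order.

Most of the work lies in building these homeomorphisms. We describe a group by
a rule for subdividing labelled intervals, and change the rule without changing
the group. The groups in question are annular diagram groups \cite{gs1}, and
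our moves are special cases of operations of Guba and Sapir \cite{gs2}. If the
order of the subintervals is forgotten, they become the moves used by Franks
\cite{franks} and Boyle \cite{boyle} for flow equivalence of shifts of finite
type. The new ingredient is a family of rules in which the order is no longer
an obstacle: half of the relations simulate a free group, and on the other half
we can perform the moves of Andrews and Curtis \cite{ac}. The isomorphisms then
come from the Euclidean algorithm.

Section~\ref{sec:def} fixes notation, and Section~\ref{sec:sgps} treats the
finite-index subgroups of $T_{n,r}$. Subdivision rules are introduced in
Section~\ref{sec:rules}, and in Section~\ref{sec:pres} we attach one to each
balanced group presentation. The classification is stated and proved in
Section~\ref{sec:main}, and the torsion elements are constructed in
Section~\ref{sec:out}.

\section{Definitions}\label{sec:def}

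Let $n\ge2$ and $r\ge1$ be integers, and put $C_r=\R/r\Z$. The points of
$\Z[1/n]$, and their images in $C_r$, are called \emph{$n$-adic}. The group
$T_{n,r}$ consists of the orientation preserving homeomorphisms of $C_r$ that
\begin{enumerate}
\item are piecewise linear with finitely many breakpoints, all of them $n$-adic,
\item have slopes which are integral powers of $n$, and
\item take $n$-adic points to $n$-adic points.
\end{enumerate}
A \emph{standard interval} is one of the form $[a/n^j,(a+1)/n^j]$, with $a\in\Z$
and $j\ge0$. An element of $T_{n,r}$ maps every sufficiently short standard
interval affinely onto a standard interval. Thus $T_{n,r}$ is also the group of
orientation preserving homeomorphisms which have this property on each piece of
some finite partition of $C_r$ into standard intervals.

The \emph{residue} of $a/n^j\in\Z[1/n]$ is the class of $a$ modulo $n-1$. This
defines a ring homomorphism $\Z[1/n]\to\Z/(n-1)$, each of whose fibres is dense
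in $\R$. The following fact is well known \cite{bs}.

\begin{lemma}\label{lem:length}
Two closed intervals with $n$-adic endpoints are related by an increasing
piecewise linear homeomorphism, with $n$-adic breakpoints and slopes that are
powers of $n$, if and only if their lengths have the same residue.
\end{lemma}

\begin{proof}
Multiplication by $n$ preserves residues, so the condition is necessary.
Conversely, cut each interval into standard intervals. The number of pieces is
congruent modulo $n-1$ to the residue of the length, and subdividing one piece
raises it by $n-1$. So the two numbers can be made equal, and we match the
pieces affinely.
\end{proof}

An \emph{arc} is an open interval of $\R$ of length less than $r$, which we
identify with its image in $C_r$. The \emph{support} of a homeomorphism is the
closure of the set of points it moves. For an arc $J$, we write $B_J$ for the
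group of elements of $T_{n,r}$ with support in $J$, and $D_J$ for the commutator
subgroup of $B_J$. The group $D_J$ is infinite and simple; see
\cite[Chapter C]{bs}.

Finally, two groups are \emph{commensurable} if they have isomorphic subgroups
of finite index.

\section{Finite-index Subgroups of $T_{n,r}$}\label{sec:sgps}

We show that $n$ and $\gcd(r,n-1)$ can be read from the action of any subgroup
of finite index on the circle.

\begin{lemma}\label{lem:trans}
Let $x_1<\dots<x_\ell$ and $x_1'<\dots<x_\ell'$ be $n$-adic points of an arc
$J$, where $x_i$ and $x_i'$ have the same residue for each $i$. Then some
element of $D_J$ takes each $x_i$ to $x_i'$.
\end{lemma}

\begin{proof}
Choose $n$-adic points $a<b$ in $J$ with all the given points strictly between
them. Lemma~\ref{lem:length} yields $g\in B_J$, supported in $[a,b]$, with
$g(x_i)=x_i'$. Since the residue class of $a$ is dense, the same argument yields
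$h\in B_J$ with $h(a)>b$. Then $hg\iv h\iv$ is the identity on $[a,b]$, so the
commutator $ghg\iv h\iv$ agrees with $g$ there.
\end{proof}

\begin{prop}\label{prop:finite}
Let $H$ have finite index in $T_{n,r}$, and put $H_J=H\cap B_J$ for each arc $J$.
\begin{enumerate}
\item The group $H_J$ contains $D_J$, and each of its orbits in $J$ is dense in $J$.
\item The group $H_J$ has exactly $n-1$ orbits on the $n$-adic points of $J$.
\item The group generated by all the $H_J$ has exactly $\gcd(r,n-1)$ orbits on
the $n$-adic points of $C_r$.
\item A point $x\in C_r$ is $n$-adic if and only if the germs at $x$ of the
elements of $H$ fixing $x$ form a non-cyclic group.
\end{enumerate}
\end{prop}

\begin{proof}
An infinite simple group has no proper subgroup of finite index, so $H$ contains
$D_J$. Any point of $J$ lies between two $n$-adic points of $J$, and
Lemma~\ref{lem:trans} moves these into any given subinterval. This proves (1).

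An element $g\in B_J$ maps $[a,x]$ onto $[a,g(x)]$ when $a$ is close enough to
the left end of $J$. So $g$ preserves residues, by Lemma~\ref{lem:length}.
Together with Lemma~\ref{lem:trans}, this shows that the orbits in (2) are the
residue classes.

Put $d=\gcd(r,n-1)$. The residue modulo $d$ is well defined on the $n$-adic
points of $C_r$, and every $H_J$ preserves it. If $x,y\in\Z[1/n]$ have the same
residue modulo $d$, then after adding a multiple of $r$ to $y$ they have the
same residue modulo $n-1$. Join them by a finite sequence of points with this
residue, in which consecutive terms lie in a common arc. Now (3) follows from
the description of the orbits in (2).

The germ of an element at a fixed point $x$ is determined by its two one-sided
slopes. If $x$ is not $n$-adic these agree, and the group of germs is cyclic. If
$x$ is $n$-adic, any pair of slopes can be prescribed on a short interval around
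$x$, and the resulting map extends to an element of $T_{n,r}$ by
Lemma~\ref{lem:length}. So the group of germs is $\Z^2$ for $T_{n,r}$, and has
finite index in $\Z^2$ for $H$.
\end{proof}

\section{Subdivision Rules}\label{sec:rules}

A \emph{rule} is a semigroup presentation $P=\langle X\mid x=w_x\ (x\in X)\rangle$
with a finite alphabet $X$ and one nonempty word $w_x$ for each letter $x$. We
call $x=w_x$ the \emph{relation of $x$}. Two nonempty words are
\emph{equivalent} if they are equal in the semigroup.

A \emph{realization} of $P$ consists of a compact interval $I_x$ of positive
length for each letter $x$, together with increasing homeomorphisms
$\varphi_x\colon I_{w_x}\to I_x$. Here, for a word $w=x_1\cdots x_\ell$, the
interval $I_w$ is formed by laying copies of $I_{x_1},\dots,I_{x_\ell}$ end to
end. We write $C_w$ for the circle obtained by joining the ends of $I_w$.

The \emph{cells} of $w$ are defined inductively. Each inclusion
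$I_{x_i}\to I_w$ is a cell with label $x_i$. If $c\colon I_x\to I_w$ is a cell
with label $x$, then the restrictions of $c\circ\varphi_x$ to the pieces of
$I_{w_x}$ are cells, labelled by the letters of $w_x$ and called the
\emph{children} of $c$. We also think of a cell as an interval in $I_w$ or
$C_w$. Two cells have disjoint interiors unless they are equal or one descends
from the other.

If $c$ and $c'$ are cells with the same label, possibly of different words, we
call $c'\circ c\iv$ a \emph{cell map}. Its restrictions to the children of $c$
are again cell maps. An orientation preserving homeomorphism $C_w\to C_{w'}$ is
\emph{cellular} if $C_w$ is a union of finitely many cells on each of which it
is a cell map. Passing to common subdivisions shows that inverses and
compositions of cellular homeomorphisms are cellular. In particular, the
cellular homeomorphisms of $C_w$ form a group $T(w)$.

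If $w'$ is obtained from $w$ by replacing one letter $x$ with $w_x$, then
$\varphi_x$, extended by the identity, is a cellular homeomorphism
$C_{w'}\to C_w$. Consequently, \emph{if $w$ and $w'$ are equivalent, there is a
cellular homeomorphism $C_{w'}\to C_w$, and $T(w)\cong T(w')$.}

A realization is \emph{fine} if the endpoints of cells are dense in each $I_x$.
When every $w_x$ has length at least two, we obtain a fine realization by taking
each $I_x$ to be $[0,1]$ and each $\varphi_x$ to be affine. We call it the
\emph{uniform} realization.

In the uniform realization of $\langle e\mid e=e^n\rangle$, the cells of $e^r$
are the standard intervals in $[0,r]$, so $T(e^r)=T_{n,r}$. Given any other fine
realization of this rule, matching the endpoints of corresponding cells defines
an increasing bijection between dense subsets of $I_e$ and $[0,1]$. It extends
to a homeomorphism which intertwines the two maps $\varphi_e$. So $T(e^r)$ is
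topologically conjugate to $T_{n,r}$ in every fine realization.

We allow the following \emph{moves} on rules, and their inverses.
\begin{itemize}
\item[(M1)] For distinct letters $x$ and $y$, replace one occurrence of $x$ in
$w_y$ by $w_x$.
\item[(M2)] Add a new letter $z$, where $w_z$ is any nonempty word in the old
letters.
\end{itemize}

\begin{lemma}\label{lem:moves}
Let $P$ and $P'$ differ by a move, and fix a fine realization of one of them.
Then the other has a fine realization with the same intervals for the common
letters, and the same group $T(w)$ for every word $w$ in the common letters.
\end{lemma}

\begin{proof}
For (M2) we take $I_z=I_{w_z}$ with $\varphi_z$ the identity, or we discard
$I_z$. The cells of a word not involving $z$ are unaffected.

For (M1), let $w_y=vxv'$ in $P$ and $w_y=vw_xv'$ in $P'$. Let
$\delta\colon I_{vw_xv'}\to I_{vxv'}$ be $\varphi_x$ extended by the identity.
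Replacing $\varphi_y$ by $\varphi_y\circ\delta$ is a bijection from the
realizations of $P$ to those of $P'$, so we can treat both directions together.

Call a cell for $P$ \emph{skipped} if it is the child of a cell labelled $y$
which corresponds to the chosen occurrence of $x$. Skipped cells have label $x$.
Since $x\ne y$, no child of a cell labelled $x$ is skipped. It follows by
induction on depth that the cells for $P'$ are exactly the cells for $P$ which
are not skipped, with the same labels. In particular the two rules have the same
endpoints of cells, and every cell map for $P'$ is one for $P$. Conversely, a
cell map for $P$ is one for $P'$ if the label is not $x$. If the label is $x$,
its restrictions to the children are cell maps for $P'$. So the cellular
homeomorphisms are the same.
\end{proof}

Two combinations of moves will be used repeatedly. First, we may replace $w_y$
by any word that is equivalent to it using only the relations of letters other
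than $y$. Second, if $z$ does not occur in $w_z$, we may \emph{eliminate} $z$ by
substituting $w_z$ for it everywhere and then deleting it.

We say that $P$ is \emph{$n$-standard at} a letter $e$ if some sequence of
moves, never deleting $e$, leads from $P$ to $\langle e\mid e=e^n\rangle$.
Lemma~\ref{lem:moves} gives the following.

\begin{corol}\label{cor:standard}
If $P$ is $n$-standard at $e$, then in any fine realization of $P$ the group
$T(e^r)$ is topologically conjugate to $T_{n,r}$.
\end{corol}

A rule can be standard at two inequivalent letters, and this is the source of
our isomorphisms.

\begin{example}\label{ex:five}
Let $P=\langle a,y,z\mid a=zy,\ y=a^3,\ z=a^2\rangle$. Eliminating $y$ and $z$
leaves $a=a^5$. Eliminating $a$ instead leaves
\[
y=zyzyzy,\qquad z=zyzy.
\]
Apply the second relation to the last four letters of the first, to get $y=zyz$.
Apply this to the first three letters of $zyzy$, to get $z=yy$. Eliminating $z$
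now leaves $y=y^5$. So $P$ is $5$-standard at both $a$ and $y$. As $y$ is
equivalent to $a^3$, we find $T_{5,1}\cong T(y)\cong T(a^3)\cong T_{5,3}$.
\end{example}

For the general case we need one family of standard rules.

\begin{lemma}\label{lem:base}
For $n\ge3$ and $q\ge1$, the rule
\[
Q_q=\langle e,y\mid e=e^qye^q,\ y=eye^{n-2}\rangle
\]
is $n$-standard at $e$.
\end{lemma}

\begin{proof}
If $q=1$, the relation of $e$ turns $w_y=(eye)e^{n-3}$ into $e^{n-2}$, and
eliminating $y$ leaves $e=e^n$. If $q\ge2$, add a letter $z$ with $w_z=eye$, and
use it to rewrite the other relations as $e=e^{q-1}ze^{q-1}$ and $y=ze^{n-3}$.
Eliminating $y$ turns the relation of $z$ into $z=eze^{n-2}$. This is $Q_{q-1}$,
and we finish by induction.
\end{proof}

\section{Rules from Group Presentations}\label{sec:pres}

Fix integers $k\ge1$ and $p\ge2$. We use $2k$ letters $e_j$ and $y_j$, indexed
by $j\in\Z/k$, and the \emph{frame relations}
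\[
e_j=e_{j+1}^{\,p}\,y_j\,e_{j+1}^{\,p}\qquad(j\in\Z/k).
\]
Let $\F$ be the free group on $e_0,\dots,e_{k-1}$. Each word $w$ has a
\emph{value} $\bar w\in\F$, determined multiplicatively by
\[
\bar e_j=e_j,\qquad \bar y_j=e_{j+1}^{-p}\,e_j\,e_{j+1}^{-p}.
\]
The frame relations preserve values. A word is \emph{padded} if its first and
last letters are among the $e_j$, and it has no subword $y_iy_j$.

The next lemma says that padded words behave like elements of $\F$. Its proof
uses a standard argument on invertible prefixes and suffixes in one-relator
monoids, which goes back to Adian \cite{adian}.

\begin{lemma}\label{lem:free}
Every element of $\F$ is the value of a padded word. Two padded words with the
same value are equivalent under the frame relations.
\end{lemma}

\begin{proof}
Write $e=e_0$. Define words $E_k=e$ and $E_j=E_{j+1}^{\,p}y_jE_{j+1}^{\,p}$ for
$j=k-1,\dots,0$. Under the frame relations, $E_j$ is equivalent to $e_j$. So
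every padded word is equivalent to a padded word in $e,y_0,\dots,y_{k-1}$. These
are exactly the words $eS$, where $S$ is a possibly empty word in
\[
t=e\qquad\text{and}\qquad t_j=y_je\quad(0\le j<k).
\]
Write $E_j=eR_j$ in this way. Then $R_k$ is empty, and
\[
R_j=U_jt_jU_j,\qquad\text{where}\quad U_j=(R_{j+1}t)^{p-1}R_{j+1}.
\]
Let $M$ be the monoid $\langle t,t_0,\dots,t_{k-1}\mid R_0=1\rangle$. Every word
$eS$ ends with the letter $e$, and $e$ is equivalent to $eR_0$. Hence $R_0$ can
be inserted into, or deleted from, any position of $S$. So if $S=S'$ in $M$,
then $eS$ and $eS'$ are equivalent.

We claim that $M$ is a group. If an invertible product in a monoid has the same
first and last factor, then that factor has both a right and a left inverse, and
so is invertible. Suppose that $R_j$ is invertible, where $j<k$. Then $U_j$ is
invertible, and hence so is $t_j$. Since $p\ge2$, the same observation shows in
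turn that $R_{j+1}$, $R_{j+1}t$ and $t$ are invertible. The claim follows by
induction, starting from $R_0=1$.

Since $\overline{eR_0}=e_0$, taking values defines a homomorphism
$\nu\colon M\to\F$. Define $\iota\colon\F\to M$ by $\iota(e_j)=tR_j$. This
formula is consistent for $j=0$ and $j=k$, because $R_0=R_k=1$ in $M$. We have
$\nu\iota(e_j)=\overline{E_j}=e_j$. Moreover $t=\iota(e_0)$ and
$tU_j=\iota(e_{j+1})^p$, so
\[
\iota(e_j)=tU_jt_jU_j=\iota(e_{j+1})^p\;t_jt\iv\;\iota(e_{j+1})^p.
\]
Thus $\iota$ is onto, and $\nu$ is an isomorphism. As the value of $eS$ is
$e_0\nu(S)$, both assertions follow.
\end{proof}

Now let $\rho=(\rho_0,\dots,\rho_{k-1})\in\F^k$, which we regard as the list of
relators of a balanced group presentation. For each $j$ choose a padded word
$W_j$ with value $\bar y_j\rho_j$. By applying a frame relation if necessary, we
take $W_j$ to have length at least two. Let $P(\rho)$ be the rule consisting of
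the frame relations and the relations $y_j=W_j$.

\begin{lemma}\label{lem:quotient}
Let $\Lambda\subseteq\Z/k$. Suppose that the values of two padded words agree
modulo the normal closure of $\{\rho_i:i\in\Lambda\}$. Then the words are
equivalent under the frame relations and the relations $y_i=W_i$ with
$i\in\Lambda$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:free}, it suffices to find, for any $a,g\in\F$ and
$i\in\Lambda$, one pair of equivalent padded words with values $a$ and
$ag\rho_ig\iv$. Take padded words $V$ and $V'$ with values $ag\bar y_i\iv$ and
$g\iv$. Then $Vy_iV'$ and $VW_iV'$ are such a pair.
\end{proof}

Call two tuples in $\F^k$ \emph{strictly equivalent} if they are joined by a
sequence of steps, each of which replaces one entry by an element congruent to
it modulo the normal closure of the other entries. Lemma~\ref{lem:quotient}
shows that \emph{if $\rho$ and $\rho'$ are strictly equivalent, then $P(\rho)$
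and $P(\rho')$ are related by moves of type \textup{(M1)}}, whichever words
$W_j$ were chosen.

Let $\Delta(\rho)$ be the determinant of the matrix whose $(i,j)$ entry is the
exponent sum of $e_j$ in $\rho_i$. A step as above adds to one row a combination
of the others, so strict equivalence preserves $\Delta$.

If we also allow the entries to be permuted, inverted and conjugated, we obtain
\emph{Andrews--Curtis equivalence}. The difference between the two notions can
be confined to one entry, by the calculation familiar from Whitehead's lemma on
elementary matrices.

\begin{lemma}\label{lem:ac}
Let $k\ge2$, and let $\rho$ be Andrews--Curtis equivalent to $\rho'$. Then
$\rho$ is strictly equivalent to a tuple which agrees with $\rho'$ in the
entries $1,\dots,k-1$.
\end{lemma}

\begin{proof}
Permuting, inverting and conjugating entries carry strictly equivalent tuples to
strictly equivalent tuples, so these operations can be postponed to the end.
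Hence $\rho$ is strictly equivalent to a tuple whose entries are, in some order,
conjugates of the entries of $\rho'$ or of their inverses.

In any two positions, and for any $g\in\F$, we have the strict equivalences
\[
(a,b)\to(a,\;bgag\iv)\to(g\iv b\iv g,\;bgag\iv)\to(g\iv b\iv g,\;gag\iv).
\]
The case $g=1$ interchanges two entries and inverts one of them, so we can put
the entries in the right order. Performing it twice gives $(a\iv,b\iv)$. The
general case followed by the inverse of the case $g=1$ gives
$(gag\iv,g\iv bg)$. Taking $a$ to be the entry in position $0$, we can therefore
invert or conjugate each of the other entries as required.
\end{proof}

From now on we take $p=2$ when forming $P(\rho)$.

\begin{prop}\label{prop:key}
Let $n\ge3$, $m=n-1$ and $k\ge2$. Suppose that $\Delta(\rho)=(-1)^{k-1}m$, and
that $\rho$ is Andrews--Curtis equivalent to
\[
\bigl(e_0^m,\ e_1\iv e_0^{c_1},\ \dots,\ e_{k-1}\iv e_0^{c_{k-1}}\bigr)
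\]
for some integers $c_j$. Then $P(\rho)$ is $n$-standard at $e_0$.
\end{prop}

\begin{proof}
Put $v_k=1$, and choose $v_{k-1},\dots,v_1$ in turn so that
$v_j\equiv c_j\pmod m$ and $a_j=v_j-4v_{j+1}$ is at least $2$. Using the relator
$e_0^m$, we may replace each $c_j$ by $v_j$. For $1\le j<k$ let
\[
\lambda_j=\bar y_j\iv e_0^{a_j}=e_{j+1}^2\,e_j\iv\,e_{j+1}^2\,e_0^{a_j}.
\]
Modulo $e_{j+1}\iv e_0^{v_{j+1}}$, which is trivial when $j=k-1$, the element
$\lambda_j$ is conjugate to $e_j\iv e_0^{v_j}$. Treating $j=1,\dots,k-1$ in this
order, we see that $\rho$ is Andrews--Curtis equivalent to
$(e_0^m,\lambda_1,\dots,\lambda_{k-1})$. By Lemma~\ref{lem:ac}, we may therefore
assume that $\rho_j=\lambda_j$ and $W_j=e_0^{a_j}$ for $1\le j<k$. This does not
change $\Delta(\rho)$.

Let $\pi\colon\F\to\Z$ send $e_0$ to $1$ and $e_j$ to $v_j$ for $1\le j<k$. Then
$\pi(\bar y_j)=a_j$ and $\pi(\lambda_j)=0$ for these $j$. In the matrix of
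exponent sums, add $v_j$ times column $j$ to column $0$ for each $j\ge1$.
Column $0$ becomes $(\pi(\rho_0),0,\dots,0)$, and the complementary minor is
triangular with diagonal entries $-1$. So $\Delta(\rho)=(-1)^{k-1}\pi(\rho_0)$,
and hence $\pi(\rho_0)=m$.

Now eliminate $y_1,\dots,y_{k-1}$, and then $e_{k-1},\dots,e_1$. This replaces
$y_j$ by $e_0^{a_j}$ and $e_j$ by $e_0^{v_j}$, and leaves the rule
\[
\langle e_0,y_0\mid e_0=e_0^q\,y_0\,e_0^q,\ y_0=W\rangle,\qquad q=2v_1,
\]
where $W$ is padded. The first relation is the frame relation for the parameters
$k=1$ and $p=q$. For these parameters $y_0$ has value $e_0^{1-2q}$, and
$1-2q=\pi(\bar y_0)$. Our substitutions preserve the image of a word under
$\pi$, so the value of $W$ is $e_0$ raised to the power
\[
\pi(\bar y_0\rho_0)=1-2q+m.
\]
The padded word $e_0y_0e_0^{n-2}$ has the same value. By Lemma~\ref{lem:free} we
may replace $W$ by this word. The result is the rule $Q_q$, which is
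$n$-standard at $e_0$ by Lemma~\ref{lem:base}.
\end{proof}

The construction of $P(\rho)$ is symmetric under cyclic permutation of the
indices. Such a permutation acts on the rows and the columns of the matrix
simultaneously, and so preserves $\Delta$. Thus Proposition~\ref{prop:key} also
holds with any $e_j$ in the role of $e_0$.

\section{The Classification}\label{sec:main}

We can now prove our main theorem.

\begin{thm}\label{main}
For integers $n,n'\ge2$ and $r,s\ge1$, the following are equivalent.
\begin{enumerate}
\item The groups $T_{n,r}$ and $T_{n',s}$ are isomorphic.
\item The groups $T_{n,r}$ and $T_{n',s}$ are commensurable.
\item We have $n=n'$ and $\gcd(r,n-1)=\gcd(s,n-1)$.
\end{enumerate}
\end{thm}

To pass from (2) to (3) we follow \cite{bcr}, and realize a commensuration as a
conjugation. To pass from (3) to (1) we find a single rule which is $n$-standard
at two letters, one of which is equivalent to a prescribed power of the other.

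The argument in \cite{bcr} uses a theorem of McCleary and Rubin on linear
orders. On the circle it is convenient to use Rubin's theorem instead. A group
$G$ of homeomorphisms of a space $Y$ is \emph{locally dense} if, for each open
set $U$ and each $x\in U$, the closure of the orbit of $x$ under
$\{g\in G: g\text{ is the identity outside }U\}$ contains a neighbourhood of $x$.

\begin{thm}[Rubin \cite{rubin}; see also \cite{bem}]\label{rubin}
Let $G$ and $G'$ be locally dense groups of homeomorphisms of locally compact
Hausdorff spaces $Y$ and $Y'$ without isolated points. For every isomorphism
$\alpha\colon G\to G'$ there is a homeomorphism $h\colon Y\to Y'$ such that
$\alpha(g)=hgh\iv$ for all $g\in G$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (1) implies (2). Suppose that $H\le T_{n,r}$ and $H'\le T_{n',s}$ are
isomorphic subgroups of finite index. Both are locally dense by
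Proposition~\ref{prop:finite}(1), so a homeomorphism $h\colon C_r\to C_s$
conjugates $H$ onto $H'$. It takes arcs to arcs and conjugates $H_J$ onto
$H'_{h(J)}$. By Proposition~\ref{prop:finite}(4), it takes the $n$-adic points
onto the $n'$-adic points. Comparing the numbers of orbits in parts (2) and (3)
of that proposition gives $n=n'$ and $\gcd(r,n-1)=\gcd(s,n-1)$.

Now assume (3), and put $m=n-1$. If $r\equiv s\pmod m$, then $e^r$ and $e^s$ are
equivalent in $\langle e\mid e=e^n\rangle$, so $T_{n,r}\cong T_{n,s}$. This
settles the case $n=2$, and we assume $n\ge3$. With $d=\gcd(r,m)$, both $r/d$
and $s/d$ are units modulo $m/d$, and every such unit lifts to a unit modulo
$m$. So there is a positive integer $u$, coprime to $m$, with
$ur\equiv s\pmod m$. It remains to prove that $T_{n,r}\cong T_{n,ur}$.

Take $k=2$ and
\[
\rho=(e_0^m,\ e_1\iv e_0^u).
\]
Then $\Delta(\rho)=-m$, so $P(\rho)$ is $n$-standard at $e_0$ by
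Proposition~\ref{prop:key}. We claim that it is also $n$-standard at $e_1$.

Consider pairs of elements of the form $e_0^ie_1^j$, and record such an element
by the vector $(i,j)$. The identity
\[
e_0^{i+i'}e_1^{j+j'}=e_0^{i'}\,(e_0^ie_1^j)\,e_1^{j'}
\]
shows that adding one vector of a pair to the other is a strict equivalence.
Also $e_0^{-i}e_1^{-j}$ is conjugate to the inverse of $e_0^ie_1^j$. These
operations generate $\mathrm{GL}_2(\Z)$, so any two bases of the same lattice in
$\Z^2$ give Andrews--Curtis equivalent pairs. Choose $v$ with
$uv\equiv1\pmod m$. The lattice
\[
\{(i,j)\in\Z^2: i+uj\equiv0\pmod m\}
\]
has index $m$, so it has the basis $(m,0),(u,-1)$ and also the basis
$(0,m),(-1,v)$. Hence $\rho$ is Andrews--Curtis equivalent to
$(e_1^m,\ e_0\iv e_1^v)$, and the claim follows from Proposition~\ref{prop:key}
with the indices interchanged.

By Lemma~\ref{lem:quotient}, the words $e_1$ and $e_0^u$ are equivalent in
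$P(\rho)$. Working in the uniform realization of $P(\rho)$ and applying
Corollary~\ref{cor:standard} twice, we obtain
\[
T_{n,r}\cong T(e_1^r)\cong T(e_0^{ur})\cong T_{n,ur}.\qedhere
\]
\end{proof}

We record two consequences. The first uses the theorem of Higman and Pardo
quoted in the introduction.

\begin{corol}
For fixed $n$, each $T_{n,r}$ is isomorphic to $T_{n,d}$ for exactly one positive
divisor $d$ of $n-1$. Moreover, $T_{n,r}\cong T_{n',s}$ if and only if
$G_{n,r}\cong G_{n',s}$.
\end{corol}

The second shows that piecewise linear maps would not have sufficed.

\begin{corol}
Let $n$ be prime, and suppose that $\gcd(r,n-1)=\gcd(s,n-1)$ but
$r\not\equiv s\pmod{n-1}$. Then $T_{n,r}$ and $T_{n,s}$ are isomorphic, but no
piecewise linear homeomorphism conjugates one onto the other.
\end{corol}

\begin{proof}
Suppose that $h$ is such a homeomorphism. After composing it with $x\mapsto-x$
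if necessary, we may assume that it preserves orientation. By
Proposition~\ref{prop:finite}(4), it takes the $n$-adic points onto the $n$-adic
points. Each slope $\mu$ of $h$ therefore satisfies $\mu\Z[1/n]=\Z[1/n]$, and so
is a power of the prime $n$.

Let $x$ be a breakpoint of $h$. The orbit of $x$ is infinite, so there is
$g\in T_{n,r}$ such that $g(x)$ is not a breakpoint of $h$. If $x$ were not
$n$-adic, then $hgh\iv$ would have a breakpoint at $h(x)$, which is not $n$-adic
either. So all breakpoints of $h$ are $n$-adic, and Lemma~\ref{lem:length} gives
$r\equiv s\pmod{n-1}$, a contradiction.
\end{proof}

\section{Torsion in $\Out(T_{n,r})$}\label{sec:out}

A symmetry of a rule induces an outer automorphism of its groups. The rule
$\langle e\mid e=e^n\rangle$ has no nontrivial symmetry permuting its letters,
but Proposition~\ref{prop:key} lets us replace it by rules that do.

\begin{thm}\label{thm:torsion}
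Let $n\ge3$ and $r\ge1$. For every positive integer $k$ coprime to $n-1$, the
group $\Out(T_{n,r})$ has an element of order $k$.
\end{thm}

The hypothesis $n\ge3$ is needed, since $\Out(T_{2,1})$ has order two
\cite{brin}. We first find a suitable symmetric presentation of $\Z/(n-1)$.

\begin{lemma}\label{lem:cyclic}
Let $n\ge3$ and $m=n-1$, and let $k\ge2$ be coprime to $m$. Put
\[
\rho_j=e_{j+1}e_{j+2}\cdots e_{j+m}\qquad(j\in\Z/k).
\]
Then $P(\rho)$ is $n$-standard at $e_0$, and $e_0$ is equivalent to $e_1$ in
$P(\rho)$.
\end{lemma}

\begin{proof}
The matrix of exponent sums is circulant. As $\zeta\mapsto\zeta^m$ permutes the
nontrivial $k$th roots of unity, we have
\[
\Delta(\rho)=\prod_{\zeta^k=1}(\zeta+\dots+\zeta^m)
=m\prod_{\zeta^k=1,\ \zeta\ne1}\zeta\,\frac{1-\zeta^m}{1-\zeta}=(-1)^{k-1}m.
\]
The identity $\rho_je_{j+m+1}=e_{j+1}\rho_{j+1}$ shows that $\rho_j$ is congruent
to $e_{j+1}e_{j+m+1}\iv$ modulo $\rho_{j+1}$. Make this replacement for
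$j=1,\dots,k-1$, in this order. The new relators correspond to all but one of
the edges of the cycle $i\mapsto i+m$ on $\Z/k$, so they form a path through all
the indices. Working outwards from $0$ along this path, we turn them by
Andrews--Curtis moves into the relators $e_j\iv e_0$ with $1\le j<k$. Modulo
these, $\rho_0$ is $e_0^m$. The first assertion now follows from
Proposition~\ref{prop:key}. Since $e_1\iv e_0$ lies in the normal closure of the
$\rho_j$, the second follows from Lemma~\ref{lem:quotient}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
We may assume $k\ge2$. Take $\rho$ as in Lemma~\ref{lem:cyclic}, and let $\tau$
be the permutation of the letters which adds $1$ to every index. Having chosen
$W_0$, we may take $W_j=\tau^j(W_0)$. Then $w_{\tau x}=\tau(w_x)$ for every
letter $x$.

In the uniform realization of $P(\rho)$, the circles of $e_0^r$ and $e_1^r$ are
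both $C_r$, and all cell maps are affine. The two words have the same intervals
as cells, and an interval labelled $x$ for $e_0^r$ is labelled $\tau x$ for
$e_1^r$. In what follows, cells and labels refer to $e_0^r$. Each cell is
strictly longer than its children, so an interval carries at most one label.

For $i\in\Z/k$, let $\Gamma_i$ be the set of orientation preserving
homeomorphisms $f$ of $C_r$ with the following property: $C_r$ is a union of
finitely many cells, and $f$ maps each of them affinely onto a cell, changing
its label by $\tau^i$. By the symmetry of the rule, the restriction of $f$ to a
child of one of these cells also changes the label by $\tau^i$. Common
subdivision therefore gives
\[
\Gamma_i\Gamma_j\subseteq\Gamma_{i+j},\qquad \Gamma_i\iv=\Gamma_{-i}.
\]
The group $\Gamma_0=T(e_0^r)$ is topologically conjugate to $T_{n,r}$, by
Lemma~\ref{lem:cyclic} and Corollary~\ref{cor:standard}. Since $e_1^r$ is
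equivalent to $e_0^r$, there is a cellular homeomorphism
$C_{e_1^r}\to C_{e_0^r}$, and it belongs to $\Gamma_1$. Hence every $\Gamma_i$ is
nonempty. If $\Gamma_i$ meets $\Gamma_j$, then the identity lies in
$\Gamma_{i-j}$, so $\tau^{i-j}$ fixes a letter and $i=j$.

It follows that the union $\Gamma$ of the $\Gamma_i$ is a group, in which
$\Gamma_0$ is normal with quotient $\Z/k$. A nontrivial homeomorphism of $C_r$
moves some arc $J$ off itself, and then commutes with no nontrivial element of
$B_J$. So $T_{n,r}$, and with it $\Gamma_0$, has trivial centralizer in the group
of homeomorphisms of the circle. Conjugation therefore embeds
$\Gamma/\Gamma_0\cong\Z/k$ in $\Out(\Gamma_0)\cong\Out(T_{n,r})$.
\end{proof}

\end{document}
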